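# Global stability and scattering for ideal MHD near Couette flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Couette flow in a uniform parallel magnetic field is nonlinearly stable for all time in the two-dimensional ideal MHD equations on $\mathbb T\times\mathbb R$. The velocity perturbation is any small Gevrey field. The initial magnetic field is the uniform field or any small Gevrey area-preserving deformation of it. The vertical components decay like $t^{-1}$, the solution scatters to a shear flow plus two Alfvén waves, and the vorticity–current pair grows linearly for all time. Stability was previously known up to time $\varepsilon^{-1}$, which was expected to be optimal.

## 1. Introduction

Let $U$ be the velocity, $B$ the magnetic field and $Z^\pm=U\pm B$. The ideal MHD equations on $\mathbb T\times\mathbb R$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, are
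$$D^\mp Z^\pm+\nabla p=0,\qquad \operatorname{div}Z^\pm=0,\qquad D^\pm=\partial_t+Z^\pm\cdot\nabla .\tag{1.1}$$
We study the steady state $U=ye_1$, $B=\alpha e_1$, for any fixed $\alpha\ne0$.

### Known results

To our knowledge, the best nonlinear result is due to Knobel [K]. Mean-free perturbations of size $\varepsilon$ in Gevrey class $1/s$, $s>1/2$, remain of size $\varepsilon$ for $t\le c\varepsilon^{-1}$, while the vorticity and current of suitable data grow like $\varepsilon t$. That paper expects this time scale to be optimal. It suggests that the growth then triggers secondary instabilities and "vorticity and current breakdown".

For the linearized equations, Liang, Wu and Zhai [LWZ] proved damping and sharp growth rates when $|\alpha|>1/2$. Li [Li] proved sharp rates and scattering for all $\alpha\neq0$ and slowly varying monotone shears.

Global nonlinear results near this state require dissipation. See Zhao and Zi [ZZ] for resistivity alone, and [D, WYZ] for viscosity and resistivity. The global results for ideal MHD without shear [BSS, HXY, CL] use the spatial separation of the two families of Alfvén waves. Along a periodic direction these waves never separate.

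### Results

Write $\langle f\rangle$ for the horizontal average and $f_{\ne}=f-\langle f\rangle$. The norm $\|\cdot\|$ is the $L^2$ norm. Frequencies are $\zeta=(k,\eta)$, and
$$\rho=|\zeta|:=\max(|k|,|\eta|).$$
We identify Fourier multipliers with their symbols.

Fix $3/5<\sigma<s_0\le1$ and $\lambda_0>0$, and put $\|f\|_{\mathcal G}=\|e^{\rho^\sigma}f\|$. We consider divergence-free data of size
$$\varepsilon=\big\|e^{\lambda_0\rho^{s_0}}(U_{in}-ye_1,\ B_{in}-\alpha e_1)\big\|.$$

For small $\varepsilon$, all magnetic field lines are closed curves around the cylinder. We call $B_{in}$ *isochronous* if every orbit of the vector field $B_{in}$ has period $2\pi/|\alpha|$. This holds for $B_{in}=\alpha e_1$ and for its push-forwards by area-preserving diffeomorphisms. It therefore holds for every field that can be produced from the uniform one by moving a perfectly conducting fluid. It places no condition on $U_{in}$.

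**Theorem 1.** *If $B_{in}$ is isochronous and $\varepsilon\le\varepsilon_0(\alpha,\sigma,s_0,\lambda_0)$, the smooth solution of (1.1) is global. There are diffeomorphisms $V=V(t,\cdot)$ of $\mathbb R$ and functions $h^\pm(t,z,v)$, $n^\pm(t,z,v)$ such that*
$$Z^\pm(t,x,y)=(V\pm\alpha)e_1+(h^\pm,n^\pm)(t,\,x-tV,\,V),\qquad V=V(t,y),$$
*and the following hold for all $t\geq0$.*

**(a) Stability.** $\|V^{-1}(t)-\mathrm{id}\|_{\mathcal G}+\|h^\pm(t)\|_{\mathcal G}\le C\varepsilon$.

**(b) Inviscid damping.** $\|n^\pm(t)\|_{\mathcal G}\le C\varepsilon(1+t)^{-1}$.

**(c) Scattering.** *There are $V_\infty$ and $h^\pm_\infty$, with $\langle h^\pm_\infty\rangle=0$, such that*
$$\|V^{-1}(t)-V_\infty^{-1}\|_{\mathcal G}+\|h^\pm(t,z,v)-h^\pm_\infty(z\pm\alpha t,v)\|_{\mathcal G}\le C\varepsilon(1+t)^{-1/4}.$$

**(d) Growth.** *With $\varepsilon_{\ne}=\|(U_{in},B_{in})_{\ne}\|$,*
$$(c\varepsilon_{\ne}-C\varepsilon^{10/9})\,t-C\varepsilon\le\|(\operatorname{curl}U+1,\ \operatorname{curl}B)(t)\|\le C\varepsilon(1+t).$$

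For example, take $B_{in}=\alpha e_1$ and perturb the velocity by a small nonzero multiple of any divergence-free Gevrey field that depends on $x$. The vorticity–current pair then grows linearly forever, and no breakdown occurs.

Without isochrony, the same proof gives the following.

**Theorem 2.** *Let $0<\theta\le1/2$ and $\varepsilon\le\varepsilon_0(\alpha,\sigma,s_0,\lambda_0,\theta)$. Put $\varepsilon_B=\|e^{\lambda_0\rho^{s_0}}(\langle B_{in}\rangle-\alpha e_1)\|$. Then the solution is smooth for*
$$0\le t\le c\,(\varepsilon_B+\varepsilon^2)^{-1/(1+\theta)}.$$
*On this interval it satisfies (a), (b), and (d) with $10/9$ replaced by $1+2\theta/9$.*

In particular, all perturbations in this Gevrey class with zero horizontal mean are stable up to time $\varepsilon^{-2+}$.

We do not prove global stability for non-isochronous fields. We also do not cover the range $1/2<s_0\le3/5$ allowed in [K].

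### Outline

The proof addresses two obstacles.

First, the shear of the perturbation has size $\varepsilon t$ and amplifies high frequencies near the critical times $t=\eta/k$. We remove this factor from the linearized equations by using the Lagrangian displacement of Frieman and Rotenberg [FR]. The pressure then loses a derivative near critical times. We recover it with a weighted energy, based on the observation that a convex combination of $Z^+$ and $Z^-$ has bounded gradient.

Second, the nonlinear transport decays only like $\varepsilon/t$. On each interval $[T,2T]$ we construct a low-frequency approximate solution, for which this transport averages out. The remainder is so small that we can afford polynomial losses in $T$. At each step we also give up a fixed fraction of an auxiliary Gevrey radius, while the norm $\mathcal G$ is preserved.

Coordinates adapted to the mean flow and weights adapted to critical times come from Bedrossian and Masmoudi [BM]. Integration by parts against Alfvén oscillations is used in [Ls, Li, WYZ]. Step 1 of Section 6 is the classical Gevrey energy method [LO].

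We use the classical Sobolev local theory for ideal MHD (see [CKS] and its references). Data in $H^\infty$ give a unique local $H^\infty$ solution, which continues while its $H^4$ norm is bounded. The usual energy proof applies to perturbations of Couette flow, because $y\partial_x$ is skew-adjoint and $[\partial_y,y\partial_x]=\partial_x$.

## 2. Set-up

### Coordinates

Let $\{f,f'\}=f_xf'_y-f_yf'_x$ and $\mathcal B(X,X')=-\{X_1,X_2'\}-\{X_1',X_2\}$. If $Z^\pm$ are divergence-free, then
$$\operatorname{div}D^\pm X=D^\pm\operatorname{div}X+\mathcal B(Z^\pm,X),\qquad D^\pm\mathcal B(X,X')=\mathcal B(D^\pm X,X')+\mathcal B(X,D^\pm X').\tag{2.1}$$

Given a small function $Y(t,v)$, set
$$x=z+tv,\quad y=v+Y(t,v),\quad J=1+Y_v,\quad g=1/J,$$
$$\partial=(\partial_z,\partial_v),\quad\partial_v^t=\partial_v-t\partial_z,\quad\nabla_t=(\partial_z,\partial_v^t),\quad\partial_\pm=\partial_t\pm\alpha\partial_z .$$
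From now on, Fourier transforms and $\partial_t$ refer to the variables $(z,v)$. Vectors keep their Cartesian components, and $\nabla,\operatorname{div},\Delta,D^\pm$ keep their physical meaning. Thus $dx\,dy=J\,dz\,dv$ and
$$\nabla=(\partial_z,g\partial_v^t),\qquad J\operatorname{div}X=\nabla_t\cdot(JX_1,X_2),\qquad\{f,f'\}=g(f_zf'_v-f_vf'_z).\tag{2.2}$$

Write
$$Z^\pm=(v\pm\alpha+h^\pm,\ n^\pm),\qquad a^\pm=Jh^\pm,\qquad\langle a^\pm\rangle=\mathfrak a\pm\mathfrak b.\tag{2.3}$$
Incompressibility reads $\partial_za^\pm+\partial_v^tn^\pm=0$. Applying $D^\pm$ to $x$ and $y$ gives
$$D^\pm=\partial_\pm+u^\pm\cdot\partial,\qquad u_2^\pm=g(n^\pm-Y_t),\qquad u_1^\pm=h^\pm-tu_2^\pm .\tag{2.4}$$
Since $J_t+\partial\cdot(Ju^\pm)=0$,
$$J(D^\mp Z_1^\pm+\partial_zp)=\partial_\mp a^\pm+\partial\cdot(u^\mp a^\pm)+n^\mp-Y_t+J\partial_zp.\tag{2.5}$$
In particular, solutions of (1.1) satisfy
$$\partial_t\mathfrak b=\partial_v\Big(gY_t\mathfrak b-\tfrac g2\langle n^-a^+-n^+a^-\rangle\Big).\tag{2.6}$$

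The symbol of $\nabla_t$ is $iK$, where $K=(k,\eta-kt)$. Its Euclidean length satisfies
$$|K|\gtrsim\rho/(1+t),\qquad |K|\ge t/(1+\rho)\ \text{ if }k\ne0.\tag{2.7}$$
The equation $\Delta q=S$ is equivalent to
$$\nabla_t\cdot\nabla_tq=JS-\nabla_t\cdot\big((J-1)\partial_zq,\ (g-1)\partial_v^tq\big).\tag{2.8}$$
Consider a weighted Fourier norm in which multiplication by $J-1$ and by $g-1$ is small. A Neumann series then bounds $\nabla_tq$ by twice the norm of $|K|^{-1}(JS)$. We call this *the elliptic estimate*.

### Norms and parameters

Fix $s\in(\sigma,s_0)$. For $0\le\lambda\le1$ put
$$\|f\|_\lambda=\|e^{\rho^\sigma+\lambda\rho^s}f\|.$$
These are algebra norms, uniformly in $\lambda$, by Young's inequality and
$$(\rho_1+\rho_2)^r\le\rho_1^r+r\rho_2^r\qquad(0\le\rho_2\le\rho_1,\ 0<r<1).\tag{2.9}$$

Fix $\theta\in(0,1/2]$. We choose, in this order: $\iota>0$ small, $\gamma\in(0,(1-s)/4]$ small, $C_1$ large, $T_0$ large, and $\varepsilon_1$ small. We work with
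$$T\ge T_0,\quad t\in[T,2T],\quad R=T^\iota,\quad\tau=e^{-\sqrt R},\quad T^{-10\gamma}\le\lambda\le1,\quad\lambda'=(1-4\gamma)\lambda.$$
Put $\varepsilon_2=\varepsilon_1+T^{-\theta}$. If $\gamma$ is small enough, then for each fixed $C$ and all large $T$,
$$\gamma\lambda R^s\ge R^{3/5},\qquad C(1+\rho)^\sigma\le\gamma\lambda\rho^s+R^{1/4}\quad\text{for all }\rho\ge0.\tag{2.10}$$
The second inequality holds because $\sup_\rho\,(C\rho^\sigma-\gamma\lambda\rho^s)\lesssim\lambda^{-\sigma/(s-\sigma)}$.

Let $P$ be the Fourier projection onto $\{\rho\le R\}$. Both theorems follow by iterating the next statement.

**Proposition 3.** *Suppose a smooth solution exists up to time $T$. Suppose that at time $T$ we have $Y=PY$ and*
$$\|a^+\|_\lambda+\|a^-\|_\lambda+\|Y\|_\lambda+\|Y_v\|_\lambda\le\varepsilon_1,\quad\|n^\pm\|_\lambda\le\varepsilon_1,\quad\|\mathfrak a\|_\lambda\le\varepsilon_1T^{-1/2},\quad\|\mathfrak b\|_\lambda\le T^{-1-\theta}.\tag{2.11}$$
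*Then the solution and $Y=PY$ extend to $[T,2T]$, and the following hold there.*

1. *The $\|\cdot\|_{\lambda'}$ norms of the increments of $a^\pm(t,z\mp\alpha t,v)$, $Y$ and $Y_v$ from time $T$ have sum at most $\varepsilon_1T^{-\theta/2}$.*
2. $\|n^\pm(t)\|_{\lambda'}\le5\varepsilon_1/T$ *and* $\|\mathfrak a(2T)\|_{\lambda'}\le\varepsilon_1(2T)^{-1/2}$.
3. $\|\mathfrak b(2T)-\mathfrak b(T)\|_{\lambda'}\le\varepsilon_1^2T^{-1/4}$.
4. *If $B_{in}$ is isochronous, then* $\|\mathfrak b(2T)\|_{\lambda'}\le(2T)^{-3/2}$.

## 3. The approximate solution

In Sections 3–5, the symbols $Z^\pm,a^\pm,p,\dots$ denote the following approximate solution.

Given $a^\pm$ and $Y$ in the range of $P$, define
$$\hat n^\pm=\frac{k}{kt-\eta}\hat a^\pm\quad(k\ne0),\qquad\langle n^\pm\rangle=0,\qquad\psi^\pm=\partial_z^{-1}n^\pm.$$
The fields (2.3) are then divergence-free. Define $p$ by
$$-\Delta p=\mathcal B(Z^+,Z^-),\qquad\langle p\rangle=-\langle n^+n^-\rangle.$$
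The formula for $\langle p\rangle$ solves the averaged equation, because $\mathcal B(Z^+,Z^-)=\operatorname{div}\operatorname{div}(Z^+\otimes Z^-)$. By (2.1), the residuals $r^\pm=D^\mp Z^\pm+\nabla p$ are divergence-free.

We solve
$$Y_t=-\mathfrak a/t,\qquad P(Jr_1^\pm)=0,\tag{3.1}$$
starting from $Y(T)$ and the projections $Pa^\pm(T)$ of the true data. By (2.5), this is a locally Lipschitz ODE in the range of $P$.

To measure coefficients, we use the algebra norm
$$|f|_*=\|\Omega\hat f\|_{L^1},\qquad\Omega=\exp\big(\tfrac12\rho^\sigma+(1-\gamma)\lambda\rho^s\big).$$
It satisfies $|\partial^jf|_*\lesssim_j\|f\|_\lambda$. We write $f=O(N)$ if, for every $j$,
$$\|\partial^jf\|_\lambda\lesssim_jR^{j+C}N\qquad\text{and}\qquad|\partial^jf|_*\lesssim_jN.$$
The exponent $C$ here is absolute, so we may choose $\iota$ with $R^C\le T^{\theta/8}$. This notation respects products and derivatives. If $f=Pf$, then $f=O(\|f\|_\lambda)$.

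**Lemma 4.** *The solution of (3.1) exists on $[T,2T]$ and satisfies (2.11) with doubled right sides. It satisfies conclusions 1–3 of Proposition 3 in the norm $\|\cdot\|_\lambda$, with right sides multiplied by $0.9$. Moreover,*
$$J-1,\ g-1,\ J_t,\ J_{tt},\ h^\pm,\ \partial_th^\pm,\ Tn^\pm,\ Tu^\pm,\ T\partial_tu^\pm,\ D^\mp Z^\pm,\ T\nabla^2p,\ T^2\nabla\partial_zp\tag{3.2}$$
*are all $O(\varepsilon_2)$. For each fixed $j$ and large $T$,*
$$|\partial^jr^\pm|_*+\|\Omega\,\partial^jr^\pm\|\le\varepsilon_1\tau^2.\tag{3.3}$$

*Proof.* Assume (2.11) with doubled right sides as a bootstrap hypothesis.

*Sizes.* A Neumann series gives $g-1=O(\varepsilon_1)$. Also $n^\pm,\psi^\pm=O(\varepsilon_1/T)$ and $Y_t,g_t=O(\varepsilon_1T^{-3/2})$. Since $a^\pm_{\ne}=tn^\pm-\partial_v\psi^\pm$, formula (2.4) becomes
$$u^\pm=g\big(\pm\mathfrak b-\partial_v\psi^\pm,\ \mathfrak a/t+\partial_z\psi^\pm\big)=O(\varepsilon_2/T).$$
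By (2.2), $\mathcal B(Z^+,Z^-)=O(\varepsilon_1/T)$. Apply the elliptic estimate inductively to derivatives of (2.8), and use (2.7) twice. This gives
$$p_{\ne}=O(\varepsilon_1T^{-3}),\qquad\langle p\rangle=O(\varepsilon_1T^{-2}).$$
By (2.5) and (3.1),
$$\partial_\mp a^\pm=-P\Big[n^\mp+\partial\cdot\big(h^\pm(-\partial_v\psi^\mp,\partial_z\psi^\mp)\big)\Big]+O(\varepsilon_1T^{-1-\theta}).\tag{3.4}$$
Hence $\partial_\mp a^\pm,\partial_\mp h^\pm=O(\varepsilon_1/T)$ and $\partial_\mp\psi^\pm=O(\varepsilon_1/T^2)$. These bounds give (3.2).

*Averaging.* Suppose that
$$\langle\varphi\rangle=0,\quad\varphi=O(N),\quad\partial_\pm\varphi=O(N/T),\qquad\varphi'=O(N'),\quad\partial_\mp\varphi'=O(N'/T).$$
Since $\partial_\mp=\partial_\pm\mp2\alpha\partial_z$,
$$\varphi\varphi'=\mp\frac1{2\alpha}\partial_\mp(\varphi'\partial_z^{-1}\varphi)+O(NN'/T).\tag{3.5}$$
The same holds with $\varphi'=N'=1$. Applied to (3.4), this gives
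$$\partial_\mp\big(a^\pm+O(\varepsilon_1/T)\big)=O(\varepsilon_1T^{-1-\theta}).$$
Together with the bound on $Y_t$, it shows that the increments in conclusion 1 are $\lesssim R^C\varepsilon_1T^{-\theta}$. The definition of $n^\pm$ gives $\|n^\pm\|_\lambda\le4\varepsilon_1/T$.

*The means.* Averaging (3.1) in $z$ gives
$$\partial_t(t\mathfrak a)=-P\partial_v\Big(g\mathfrak a^2+\tfrac t2\langle n^-h^++n^+h^-\rangle\Big).$$
By (3.5), the right side is $\partial_tO(\varepsilon_1^2)+O(\varepsilon_1^2/T)$. Therefore
$$\|t\mathfrak a(t)-T\mathfrak a(T)\|_\lambda\lesssim R^C\varepsilon_1^2.$$
This improves the bootstrap bound on $\mathfrak a$ and gives $\|\mathfrak a(2T)\|_\lambda\le0.6\,\varepsilon_1T^{-1/2}$.

The function $\mathfrak b$ satisfies (2.6) with $P$ applied to the right side. There the leading terms cancel:
$$\langle n^-a^+-n^+a^-\rangle=\langle n^+\partial_v\psi^--n^-\partial_v\psi^+\rangle.$$
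Another use of (3.5) yields
$$\|\mathfrak b(t)-\mathfrak b(T)\|_\lambda\lesssim R^C\big(\varepsilon_1T^{-1/2}\sup\|\mathfrak b\|_\lambda+\varepsilon_1^2T^{-2}\big).$$
Since $\|\mathfrak b\|_\lambda\le2\min(\varepsilon_1,T^{-1-\theta})$, this proves conclusion 3 and closes the bootstrap.

*The residual.* We have $\nabla_t\cdot(Jr^\pm_1,r^\pm_2)=0$ and $P(Jr_1^\pm)=0$, so $Pr_2^\pm=0$. Thus $(Jr_1^\pm,r_2^\pm)=O(\varepsilon_1)$ has spectrum in $\{\rho\ge R\}$. Passing to the weight $\Omega$ gains the factor $e^{-\gamma\lambda R^s}\le e^{-R^{3/5}}$, which proves (3.3). ∎

## 4. Weights

Define
$$m=1+\frac\rho t,\qquad\ell=\operatorname{dist}(\rho,\{t,2t,3t,\dots\}),\qquad\nu=\frac m{m+\ell}+\frac mt,$$
$$\beta=\frac1{1+\sqrt m\,\nu},\qquad\mu=1-\beta=\beta\sqrt m\,\nu,\qquad\kappa=\min\Big(m,\,1+\frac{|K|}t\Big).$$
The function $\mu$ will bound the growth rate of the linearized problem. Since $\ell\le t$,
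$$\frac1{1+t}\le\mu\lesssim\min(1,m^{3/2}/\ell)\le m\,\ell^{-2/3}.\tag{4.1}$$
For $t\in[T,2T]$ we also have
$$m\lesssim|k|+\kappa,\qquad\frac{|k|}{|K|}\lesssim\frac\nu\kappa .\tag{4.2}$$
The first bound follows from $\rho\le|k|t+|K|$. For the second, let $k\ne0$. If $|\eta|\le|k|t/2$, then $\kappa|k|/|K|\le2m/t$. Otherwise $\rho=|\eta|$, $|k|\le2m$ and $|K|\ge\ell$, so
$$\kappa|k|/|K|\le|k|/|K|+|k|/t\lesssim\nu.$$

Since $|\partial_\rho\ell|\le1$ and $|\partial_t\ell|\le m$ almost everywhere,
$$|\partial_t\log w|+\frac\rho t|\partial_\rho\log w|\lesssim\frac m{m+\ell}\lesssim\mu\qquad\text{for }w=m,\nu,\beta,\mu.\tag{4.3}$$

**Lemma 5.** *The function $G(t,\rho)=\int_0^{\min(t,2\rho)}\mu(t',\rho)\,dt'$ satisfies*
$$G\lesssim\rho^{3/5},\qquad\frac\rho t|\partial_\rho G|\lesssim\mu+\frac{\rho^{3/5}}t,\qquad|G(t,\rho)-G(t,\rho')|\lesssim1+|\rho-\rho'|^{3/5}.$$

*Proof.* For the first bound we may assume $\rho\ge1$. Times $t'\le\rho^{3/5}$ contribute at most $\rho^{3/5}$. For the other times, substitute $r=\rho/t'$ and use (4.1). Their contribution is at most
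$$C\rho^{1/3}\int_{1/2}^{\rho^{2/5}}r^{-1/3}\operatorname{dist}(r,\mathbb N)^{-2/3}\,dr\lesssim\rho^{1/3+4/15}=\rho^{3/5}.$$

Under $(t,\rho)\mapsto(ct,c\rho)$ with $c\ge1$, the function $\mu$ is multiplied by a factor in $[1/c,1]$. Hence $G(t,\rho)\le G(ct,c\rho)\le cG(t,\rho)$. Differentiating at $c=1$ gives $0\le t\partial_tG+\rho\partial_\rho G\le G$. Therefore
$$|\partial_\rho G|\le\frac t\rho\,\mu\,\mathbf 1_{\rho>t/2}+C\rho^{-2/5},$$
which gives the second bound.

For $\rho\ge t^{5/3}$, the first term on the right is at most $\rho^{-2/5}$. For smaller $\rho$ it is $\lesssim\ell^{-2/3}$, by (4.1). For any interval $I\subset[0,t^{5/3}]$,
$$\int_I\ell^{-2/3}\,d\rho\lesssim|I|^{1/3}+|I|t^{-2/3}\lesssim1+|I|^{3/5}.$$
Integration gives the third bound. ∎

Set $\lambda_1(t)=\lambda(1-\gamma t/T)$ and $\lambda_2(t)=\lambda_1(t)-\gamma\lambda$, and define
$$A=\exp\Big(\lambda_2\rho^s-C_1G-C_1\frac tT(1+\rho^{3/5})\Big),\qquad\Lambda=\mu+\frac{\lambda\rho^s+\rho^{3/5}}T.$$

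**In Sections 4 and 5, the constants $c$, $C$ and those implicit in $\lesssim$ are independent of $C_1$. Constants $C'$ may depend on $C_1$.** By our order of choices, $C'\varepsilon_2$ is as small as we wish.

For $t>2\rho$, (4.1) gives $\mu\lesssim1/T$. Hence Lemma 5 implies
$$C_1\mu+\Lambda\lesssim-\frac{\partial_tA}A\le C'\Lambda,\qquad\frac\rho t|\partial_\rho A|\le C'\Lambda A,\tag{4.4}$$
$$A(\zeta)\le C'A(\zeta')\exp\big(\lambda_2|\zeta-\zeta'|^s+C'|\zeta-\zeta'|^{3/5}\big).\tag{4.5}$$
Since $\sigma>3/5$, this exponential times any fixed power of $1+|\zeta-\zeta'|$ is at most $C'\Omega(\zeta-\zeta')$.

Call a positive weight $w$ *temperate* if $w(\zeta)\le C(1+|\zeta-\zeta'|)^Cw(\zeta')$, uniformly in $t$, $T$ and $\lambda$. The weights $m,\nu,\beta,\mu,\kappa,\Lambda,1+\Lambda,1+\rho$ are temperate, as are products of their powers. Indeed, $m$, $\ell$ and $|K|/t$ are uniformly Lipschitz in $\zeta$, and $\Lambda\gtrsim1/T$. For temperate $w$, Young's inequality gives
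$$\|wA(\varphi f)\|\le C'|\varphi|_*\|wAf\|.\tag{4.6}$$

Now let $\mathcal A=wA$, where $w$ is $\mu$, $\mu^2$, $\beta$ or a fixed power of $1+\rho$. Then
$$\frac{|\zeta'|}t|\mathcal A(\zeta)-\mathcal A(\zeta')|\le C'\Lambda(\zeta)^{1/2}\Lambda(\zeta')^{1/2}\,\mathcal A(\zeta')\,\Omega(\zeta-\zeta').\tag{4.7}$$
If $|\zeta-\zeta'|\le|\zeta'|/2$, this follows from the mean value theorem in $\rho$ and (4.3)–(4.5). Otherwise it follows from (4.5) and $|\zeta'|/t\lesssim\Lambda|\zeta-\zeta'|$. Combining the same argument with (4.5) gives
$$\big(m(\zeta)+m(\zeta')\big)|\mathcal A(\zeta)-\mathcal A(\zeta')|\le C'(1+\Lambda(\zeta))^{1/2}(1+\Lambda(\zeta'))^{1/2}\,\mathcal A(\zeta')\,\Omega(\zeta-\zeta').\tag{4.8}$$

Integrals below are with respect to $dz\,dv$.

**Lemma 6.** *Let $D$ be $D^+$ or $D^-$. Let $\chi=1$ or $\chi=\frac12+O(\varepsilon_2)$. Then*
$$\frac d{dt}\int\chi J|\mathcal Af|^2+c\|(C_1\mu+\Lambda)^{1/2}\mathcal Af\|^2\le2\int\chi J\,\mathcal Af\cdot\mathcal ADf+\int J(D\chi)|\mathcal Af|^2.$$

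*Proof.* The flow of $D$ preserves the measure $J\,dz\,dv$, and
$$D\mathcal Af=\mathcal ADf+(\partial_t\mathcal A)f+[u^\pm\cdot\partial,\mathcal A]f.$$
Pair $(\partial_t\mathcal A)f$ with the constant part of $\chi J$ times $\mathcal Af$. For large $C_1$, (4.3) and (4.4) show that this produces the dissipative term. The variable part of $\chi J$ and the commutator contribute at most $C'\varepsilon_2\|\Lambda^{1/2}\mathcal Af\|^2$, by (4.6), (4.7) and $|u^\pm|_*\lesssim\varepsilon_2/T$. They are absorbed. ∎

## 5. The linear estimate for the displacement

This section is the core of the proof. We assume that all norms appearing in it are finite, as they will be in the application.

**Proposition 7.** *Let $\xi$ be divergence-free on $[T,t_1]\subset[T,2T]$. Put $W^\pm=D^\pm\xi$ and $X=(W^+,W^-,\xi)$. Suppose that*
$$D^\mp W^\pm+(\xi\cdot\nabla)\nabla p+\nabla q=f^\pm.\tag{5.1}$$
*Then*
$$\sup_{[T,t_1]}\|AX\|\le T^C\Big(\|AX(T)\|+\sup_{[T,t_1]}\|(1+\rho)Af\|\Big).$$

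*Proof.* Write $W=(W^+,W^-)$. The notation $F\preceq\sum_iw_iF_i$ means
$$\|wAF\|\lesssim\sum_i\|ww_iAF_i\|\quad\text{for temperate }w.$$
Only finitely many $w$ are used. By (4.6), multiplication by a coefficient that is $O(\varepsilon_2)$ has norm $C'\varepsilon_2\ll1$ in each of these spaces. The constants in $\preceq$ are therefore independent of $C_1$, and $\nabla q$ and $\nabla_tq$ have equivalent norms.

**Step 1: consequences of incompressibility.** We have
$$2\alpha\partial_z\xi=W^+-W^--(u^+-u^-)\cdot\partial\xi.$$
The last term is bounded by $C'\varepsilon_2\,m\xi$ in each weighted norm. By (4.2) and absorption, $m\xi\preceq W+\kappa\xi$. Since $\partial_\pm\xi=W^\pm-u^\pm\cdot\partial\xi$, we obtain
$$W,\ \partial_\pm\xi,\ m\xi\ \preceq\ \kappa X.\tag{5.2}$$

If $\partial_v^tF=\partial_zF'$, then $|\hat F|\le\frac{|k|}{|K|}(|\hat F|+|\hat F'|)$. Apply this and (4.2) to the identities
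$$\partial_v^t\xi_2=-\partial_z(J\xi_1),\qquad\partial_v^t\partial_\pm\xi_2=\partial_z(\xi_2-J_t\xi_1-J\partial_\pm\xi_1).$$
Using (5.2) and $W_2^\pm=\partial_\pm\xi_2+u^\pm\cdot\partial\xi_2$, we get
$$\xi_2\preceq\frac\nu\kappa\xi,\qquad W_2,\ \partial_\pm\xi_2,\ m\xi_2\ \preceq\ \nu X.\tag{5.3}$$

Put $F^\pm=f^\pm-(\xi\cdot\nabla)\nabla p$. By (3.2), (5.3) and $\min(1,\nu)\lesssim\mu$,
$$F^\pm\preceq f+T^{-2}\xi_1+T^{-1}\xi_2\preceq f+T^{-1}\mu\xi.\tag{5.4}$$

**Step 2: two pressure bounds.** We claim that
$$\partial_zq\preceq m\nu^2X+\nu F,\qquad\frac\kappa m\nabla_tq\preceq X+Tf.\tag{5.5}$$

Write $D^-W^+=\partial_-\partial_+\xi+Q$, where
$$Q=u^-\cdot\partial W^++u^+\cdot\partial\partial_-\xi+(\partial_-u^+)\cdot\partial\xi.$$
By (5.2) and (5.3), $Q\preceq m\kappa X$ and $Q_2\preceq m\nu X$. Take the divergence of (5.1), and use the constraint on $\xi$ differentiated twice. This gives
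$$J\Delta q=J\operatorname{div}F^+-\partial_v^tQ_2-\partial_z\big(JQ_1+2\partial_t\xi_2-2J_t\partial_t\xi_1-J_{tt}\xi_1\big).$$
The expression in parentheses is $\preceq m\kappa X$. Apply the elliptic estimate, bounding $|k|/|K|$ once by (4.2) and once by $1$. We obtain
$$\nabla_tq\preceq m\nu X+F,\qquad\nabla_tq\preceq m\kappa X+F.\tag{5.6}$$
The first bound in (5.5) follows by one more use of (4.2).

For the second bound, (2.1) gives another formula:
$$\Delta q=\operatorname{div}F^+-\mathcal B(Z^-,W^+)-\mathcal B(Z^+,W^-)-\mathcal B(D^-Z^+,\xi).$$
By (2.2) and (3.2), the brackets involve only $\partial$-derivatives, with bounded coefficients. They are therefore $\preceq(1+\rho)X$. By (5.4), $\operatorname{div}F^+\preceq(1+\rho)(\xi+Tf)$.

Expand the last term of (2.8) and absorb its second-order part. This gives $|K|^2q\preceq\Delta q+\nabla_tq$. Hence
$$\frac{|K|}t\nabla_tq\preceq mX+(1+\rho)f+t^{-1}\nabla_tq.$$
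Now use $\kappa\lesssim|K|/t+1/\kappa$ and the second bound in (5.6). The term $t^{-1}\nabla_tq$ is absorbed, so $\kappa\nabla_tq\preceq mX+(1+\rho)f$. Since $1+\rho\le tm$, (5.5) follows.

**Step 3: the energy.** Define
$$\chi^\pm=\frac{\alpha\mp h^\mp}{2\alpha+h^+-h^-}=\frac12+O(\varepsilon_2).$$
Then $\chi^++\chi^-=1$, and
$$\mathbf S:=\chi^+Z^++\chi^-Z^-=\big(v,\ \chi^+n^++\chi^-n^-\big).$$
The horizontal oscillations have cancelled. Consequently $\nabla\mathbf S$ is a constant matrix plus $O(\varepsilon_2)$, although $\nabla Z^\pm$ can be as large as $\varepsilon_1T$.

Put $E=(W,\mu\xi)$ and
$$\mathcal E=\int J|\mu A\xi|^2+\sum_\pm\int J|\beta AW_1^\pm|^2+\sum_\pm\int\chi^\pm J|\mu^2AW^\pm|^2.$$
By (5.3), $\beta W_2\preceq\mu X$. Since $\beta+\mu=1$, it follows that $W\preceq\beta W_1+\mu W+\mu\xi$. Use $\mu\le c+\mu^2/c$ with $c$ small, and absorb. We get
$$E\preceq\mu\xi+\beta W_1+\mu^2W.$$
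Thus $\mathcal E\approx\|AE\|^2$. Likewise, the three dissipative terms supplied by Lemma 6 together control $c\|(C_1\mu+\Lambda)^{1/2}AE\|^2$. It remains to estimate the right sides in that lemma.

For the first part of $\mathcal E$, use $D^+\xi=W^+$. The contribution is $\lesssim\|\mu^{1/2}AE\|^2$.

For the second part, use $D^\mp W_1^\pm=F_1^\pm-\partial_zq$. Since $\beta^2m\nu^2=\mu^2$, (5.4) and (5.5) give
$$\beta^2(F_1^\pm-\partial_zq)\preceq\mu E+f.$$
The contribution is therefore
$$\lesssim\|\mu^{1/2}AW\|\,\|\mu^{-1/2}\beta^2A(F_1-\partial_zq)\|\lesssim\|\mu^{1/2}AE\|^2+T\|Af\|^2.$$

For the third part, let $\mathcal A=\mu^2A$, so that $\|\mathcal AX\|\le\|\mu AE\|$. The terms containing $D^\mp\chi^\pm$ or $F^\pm$ are $\lesssim\|\mu AE\|^2+\|Af\|^2$. Only the pressure term remains:
$$\Pi=\sum_\pm\int\chi^\pm J\,\mathcal AW^\pm\cdot\mathcal A\nabla q.$$

**Step 4: cancellation in the pressure term.** Let $\Theta=\chi^+W^++\chi^-W^-$. Commute the coefficients through $\mathcal A$. In the second component, move $J$ onto the pressure and use $J\partial_yq=\partial_v^tq$. This gives
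$$\Pi=\int\mathcal A(J\Theta_1,\Theta_2)\cdot\mathcal A\nabla_tq+\Pi',$$
where $\Pi'$ collects the commutators of $\mathcal A$ with $\chi^\pm J$, $\chi^\pm$ and $J$. By (4.8), (5.5) and $(1+\Lambda)\mu^2\le2\Lambda$,
$$\begin{aligned}|\Pi'|&\le C'\varepsilon_2\|(1+\Lambda)^{1/2}\mathcal AW\|\,\|(1+\Lambda)^{1/2}m^{-1}\mathcal A\nabla_tq\|\\&\le C'\varepsilon_2\big(\|\Lambda^{1/2}AE\|^2+T^2\|(1+\rho)Af\|^2\big).\end{aligned}$$

In physical variables, $\Theta=(\partial_t+\mathbf S\cdot\nabla)\xi$. Since $\operatorname{div}\xi=0$, the field $\Theta$ has the same divergence as
$$\Theta'=\xi\cdot\nabla\mathbf S-\xi\operatorname{div}\mathbf S,$$
and $\Theta'\preceq\xi$. By (2.2) and integration by parts, we may replace $\Theta$ by $\Theta'$ in the main term. By (5.2) and (5.5), that term is
$$\lesssim\Big\|\frac m\kappa\mathcal A\xi\Big\|\,\Big\|\frac\kappa m\mathcal A\nabla_tq\Big\|\lesssim\|\mathcal AX\|\big(\|\mathcal AX\|+T\|Af\|\big).$$

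Altogether,
$$\frac{d\mathcal E}{dt}+c\|(C_1\mu+\Lambda)^{1/2}AE\|^2\le C\|\mu^{1/2}AE\|^2+C'\varepsilon_2\|\Lambda^{1/2}AE\|^2+CT^2\|(1+\rho)Af\|^2.$$
Choose $C_1$ large and then $\varepsilon_2$ small, so that the first two terms on the right are absorbed. Integration in time and the bound $\mu\gtrsim1/T$ finish the proof. ∎

## 6. The remainder

From now on $C_1$ is fixed, and all constants may depend on it. We put bars on the approximate solution, and express the true solution in the coordinates of Lemma 4.

Let $\delta^\pm=Z^\pm-\bar Z^\pm$ and $q=p-\bar p$. Then
$$\bar D^\mp\delta^\pm+\delta^\mp\cdot\nabla\bar Z^\pm+\nabla q=N^\pm:=-r^\pm-\delta^\mp\cdot\nabla\delta^\pm.\tag{6.1}$$
At time $T$ we have $(J\delta_1^\pm,\delta_2^\pm)=(1-P)(a^\pm,n^\pm)$. By (2.10), for each fixed $j$,
$$\|\Omega\,\partial^j\delta(T)\|\le\varepsilon_1\tau^2.\tag{6.2}$$
For a vector $X$, write $\tilde X=(X_1-tgX_2,\ gX_2)$, so that $X\cdot\nabla=\tilde X\cdot\partial$.

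**Lemma 8.** *The true solution is smooth on $[T,2T]$, and $\|(1+\rho)\delta\|_{\lambda'}\le\varepsilon_1T^{-10}$ there.*

*Proof.* For two frequencies $\zeta_1,\zeta_2$, let $\rho_>$ and $\rho_<$ be the larger and smaller of their moduli. Lemma 5, (2.9) and (2.10) give
$$(1+\rho)^4e^{\rho^\sigma+\lambda'\rho^s}\le e^{R^{1/4}}A\tag{6.3}$$
and
$$A(\zeta_1+\zeta_2)\le A(\rho_>)e^{s\lambda_2\rho_<^s+C(1+\rho_<)^{3/5}}\le e^{R^{1/4}}(1+\rho_<)^{-2}A(\rho_>)A(\rho_<).$$
The last inequality implies
$$\|A(ff')\|\lesssim e^{R^{1/4}}\|Af\|\,\|Af'\|.\tag{6.4}$$

Let $M=T^{10}$. Suppose that on $[T,t_1]$ the solution is smooth and
$$\|\mathbf 1_{\rho\le M}A\delta\|\le\varepsilon_1\tau.\tag{6.5}$$
The left side is continuous in time, and the inequality is strict at time $T$. We will improve it.

**Step 1: a crude bound at all frequencies.** For $L\ge M$, put
$$\omega=\min(\rho,L)^s,\qquad A_L=(1+\rho)^4e^{\lambda_1\omega},\qquad\mathsf w=\|(1+\rho)^4e^{s\lambda_1\omega}\delta\|.$$
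The norms $\|A_L\delta\|$ and $\mathsf w$ are finite and continuous in time. Inequality (2.9) with $r=s$ also holds for $\omega$. Hence
$$A_L(\zeta_1+\zeta_2)\lesssim A_L(\rho_>)e^{s\lambda_1\omega(\rho_<)},$$
$$|\zeta_1|\,|A_L(\zeta_1+\zeta_2)-A_L(\zeta_1)|\lesssim\big(1+\lambda\,\omega(\zeta_1+\zeta_2)^{1/2}\omega(\rho_>)^{1/2}\big)A_L(\rho_>)\,\rho_<e^{s\lambda_1\omega(\rho_<)}.$$
The second inequality follows from the mean value theorem if $|\zeta_2|\le|\zeta_1|/2$, and from the first inequality otherwise.

The pressure satisfies
$$-\Delta q=\operatorname{div}(\delta^-\cdot\nabla\bar Z^++\delta^+\cdot\nabla\bar Z^-)+\mathcal B(\delta^+,\delta^-).$$
The symbol of $J\mathcal B$ is $\lesssim|\zeta_1+\zeta_2|\,\rho_<$. The elliptic estimate and (2.7) therefore give
$$\|A_L\nabla q\|\lesssim T(1+\mathsf w)\|A_L\delta\|.$$

Apply $A_L$ to (6.1), treating $\bar D^\mp+\tilde\delta^\mp\cdot\partial$ as the transport operator. Its flow preserves $J\,dz\,dv$. In the quadratic commutator, place the factor of smaller frequency in Fourier $L^1$. In the commutator with $\bar u^\mp$, use $|\bar u^\mp|_*\lesssim\varepsilon_2/T$. We obtain
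$$\begin{aligned}\frac d{dt}\int J|A_L\delta|^2+\frac{\gamma\lambda}T\|\omega^{1/2}A_L\delta\|^2\le{}&C\lambda\Big(\frac{\varepsilon_2}T+T\mathsf w\Big)\|\omega^{1/2}A_L\delta\|^2\\&+CT(1+\mathsf w)\|A_L\delta\|^2+\|A_Lr\|^2.\end{aligned}\tag{6.6}$$

Splitting at $\rho=M$ and using (6.3) and (6.5), we have
$$\mathsf w\le e^{R^{1/4}}\varepsilon_1\tau+e^{-\gamma\lambda M^s}\|A_L\delta\|,\qquad\gamma\lambda M^s\ge T^5.$$
As long as $\|A_L\delta\|\le e^{T^4}$, this gives $\mathsf w\le T^{-3}$. Then (6.6), (6.2), (3.3) and Gronwall's lemma give $\|A_L\delta\|\le\varepsilon_1e^{T^3}$. By continuity, this bound holds on all of $[T,t_1]$.

Let $L\to\infty$, and note that $A\le e^{-\gamma\lambda\rho^s}e^{\lambda_1\rho^s}$. Write
$$[f]_j=\sup_{[T,t_1]}\|(1+\rho)^jAf\|.$$
Splitting again at $\rho=M$ gives
$$[\delta]_j\le T^C\varepsilon_1\tau.\tag{6.7}$$
Here and below, $j$ ranges over a sufficiently large fixed finite set. By (6.4) and (3.3),
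$$[N^\pm]_j\le T^Ce^{R^{1/4}}\varepsilon_1\tau^2\le\varepsilon_1\tau^{3/2}.\tag{6.8}$$

**Step 2: the displacement.** Let $\mathcal L^\pm X=\bar D^\pm X-X\cdot\nabla\bar Z^\pm$, so that $[\bar D^\pm,X\cdot\nabla]=(\mathcal L^\pm X)\cdot\nabla$. In the components $\tilde X$, the equation $\mathcal L^+X=X'$ reads
$$\bar D^+\tilde X=\tilde X\cdot\partial\bar u^++\tilde X'.$$
The coefficient $\partial\bar u^+$ is $O(\varepsilon_2/T)$. Lemma 6 and Gronwall's lemma give
$$[X]_j\le T^C\big(\|(1+\rho)^jAX(T)\|+[\mathcal L^+X]_j\big).\tag{6.9}$$
The usual Fourier truncation of this linear transport equation shows that the left side is finite when the right side is.

Define $\xi$ and $e$ by
$$\mathcal L^+\xi=\delta^+,\qquad\xi(T)=0,\qquad e=\mathcal L^-\xi-\delta^-.$$
Since $\operatorname{div}\mathcal L^+\xi=\bar D^+\operatorname{div}\xi$, the field $\xi$ is divergence-free. By (6.7) and (6.9), $[\xi]_j\le T^C\varepsilon_1\tau$.

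Put $d=r^--r^+$. Then $[\bar D^+,\bar D^-]=d\cdot\nabla$. Subtracting the two equations (6.1) gives $\mathcal L^-\delta^+-\mathcal L^+\delta^-=N^+-N^-$. By the Jacobi identity,
$$\mathcal L^+e=N^+-N^-+d\cdot\nabla\xi-\xi\cdot\nabla d,\qquad e(T)=(\delta^+-\delta^-)(T).$$
Thus (6.9), (6.8), (6.2) and (3.3) give $[e]_j\le T^C\varepsilon_1\tau^{3/2}$.

The fields $W^\pm=\bar D^\pm\xi$ satisfy
$$W^+=\delta^++\xi\cdot\nabla\bar Z^+,\qquad W^-=\delta^-+e+\xi\cdot\nabla\bar Z^-.\tag{6.10}$$
Applying $\bar D^-$ to the first identity gives
$$\bar D^-W^+=\bar D^-\delta^++(\delta^-+e)\cdot\nabla\bar Z^++\xi\cdot\nabla(r^+-\nabla\bar p).$$
When we substitute (6.1), the large term $\delta^-\cdot\nabla\bar Z^+$ cancels. Also $\bar D^+W^-=\bar D^-W^++d\cdot\nabla\xi$. Hence (5.1) holds with
$$f^+=N^++e\cdot\nabla\bar Z^++\xi\cdot\nabla r^+,\qquad f^-=f^++d\cdot\nabla\xi.$$

These satisfy $[f^\pm]_1\le T^C\varepsilon_1\tau^{3/2}$, and $W^\pm(T)=\delta^+(T)$. Proposition 7 and (6.10) now give
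$$[\delta]_0\le T^C\varepsilon_1\tau^{3/2}\le\tfrac12\varepsilon_1\tau.$$

This improves (6.5). Step 1 also bounds the $H^4$ norm, so the solution and (6.5) extend to time $2T$. The stated estimate follows from (6.3). ∎

## 7. Conclusion of the proofs

### Proof of Proposition 3

Conclusions 1 and 2 follow from Lemmas 4 and 8.

For conclusion 3, compare (2.6) with its projected version for $\bar{\mathfrak b}$. Every term on the right side is quadratic. By Lemma 8 and (2.10),
$$\|\partial_t(\mathfrak b-\bar{\mathfrak b})\|_{\lambda'}\lesssim R^C\varepsilon_1^2T^{-10}.$$
Integration and Lemma 4 give conclusion 3.

For conclusion 4, we work at time $2T$. The flow of $U$ pushes $B_{in}$ forward to $B$, so $B$ is isochronous. Write $B=\alpha(\partial_y\Phi,-\partial_x\Phi)$. The level sets $\{\Phi=c\}$ are graphs $y=\Gamma(x,c)$, and the period along such a graph is $|\alpha|^{-1}\int\partial_c\Gamma\,dx$. Hence $\langle\partial_c\Gamma\rangle=1$.

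Normalize $\Phi$ so that $\langle\Gamma\rangle=c$, and put $\phi=\Phi-y$. Then $\phi$ vanishes somewhere on each horizontal circle, so $\|\phi\|\lesssim\|\partial_z\phi\|$. Moreover, for integrable $F$,
$$\int F(\Phi)\,dx\,dy=\int F(y)\,dx\,dy.\tag{7.1}$$
We have $-2\alpha\partial_z\phi=n^+-n^-$ and $\alpha\partial_v\langle\phi\rangle=\mathfrak b$. Lemmas 4 and 8 therefore give $\|\phi\|_{\lambda'}\lesssim1/T$.

Let $H(v)=v+Y(v)$, and define $\varphi$ by $\Phi=H(v+\varphi)$. Since $Y=PY$ is entire, this equation reads
$$\phi=J\varphi+\sum_{j\ge2}\frac{Y^{(j)}}{j!}\varphi^j,\qquad\|Y^{(j)}\|_{\lambda'}\le2\varepsilon_1R^{j-1}.$$
The contraction principle gives
$$\|\varphi\|_{\lambda'}\lesssim T^{-1},\qquad\|\phi-J\varphi\|_{\lambda'}\lesssim RT^{-2}.$$

Use (7.1) with $F=f\circ H^{-1}$, where $f$ is a Schwartz function with spectrum in $(-R,R)$. It gives $\int J\,[f(v+\varphi)-f(v)]=0$. The Taylor expansion of this integral converges absolutely. Since $f$ is arbitrary,
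$$P\partial_v\langle J\varphi\rangle=P\sum_{j\ge2}\frac{(-\partial_v)^j}{j!}\langle J\varphi^j\rangle.$$
The right side has $\|\cdot\|_{\lambda'}$ norm $\lesssim R^2T^{-2}$. Hence $\|P\mathfrak b\|_{\lambda'}\lesssim R^2T^{-2}$. Since $\bar{\mathfrak b}=P\bar{\mathfrak b}$, Lemma 8 gives $\|(1-P)\mathfrak b\|_{\lambda'}\lesssim T^{-10}$. Conclusion 4 follows. ∎

### Proof of Theorems 1 and 2

For Theorem 1, take $\theta=1/2$.

*The interval $[0,T_0]$.* Set $Y=0$. Repeat the derivation of (6.6) with $\bar Z^\pm=(v\pm\alpha,0)$, $r=0$ and radius $3-t/T_0$. Constants may now depend on $T_0$, and we use $\mathsf w\le\|A_L\delta\|$. For small $\varepsilon$, a continuity argument gives a smooth solution on $[0,T_0]$ with
$$\|e^{2\rho^s}(a^\pm,n^\pm)\|\le C\varepsilon.$$
By (2.6), $\|\mathfrak b(T_0)\|_1\le C(\varepsilon_B+\varepsilon^2)$. Thus (2.11) holds at time $T_0$, with $\lambda=1$ and $\varepsilon_1=C\varepsilon$.

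*Iteration.* Apply Proposition 3 at the times $T_j=2^jT_0$, with
$$\lambda=(1-4\gamma)^j\ge T_j^{-10\gamma}.$$
After step $j$, multiply $\varepsilon_1$ by $1+T_j^{-\theta/2}$. The product of these factors is at most $2$. Conclusions 1 and 2 reproduce every hypothesis in (2.11) except the one on $\mathfrak b$.

In the isochronous case, conclusion 4 supplies that hypothesis, and the iteration continues forever. In general, conclusion 3 bounds the norm of $\mathfrak b(T_j)$ by $C(\varepsilon_B+\varepsilon^2)$. The iteration then continues while this quantity is at most $T_j^{-1-\theta}$. This is the time range in Theorem 2.

Let $V(t,\cdot)$ be the inverse of $v\mapsto v+Y(t,v)$. Since $\|\cdot\|_{\mathcal G}\le\|\cdot\|_\lambda$ for every $\lambda\ge0$, we obtain (a) and (b). Summing conclusion 1 over the dyadic intervals gives (c). The limit profiles have zero mean because $\mathfrak a(T_j)$ and $\mathfrak b(T_j)$ tend to zero.

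*Growth.* By (2.2) and the bounds just proved,
$$\|\operatorname{curl}Z^\pm+1-tg\,\partial_zh^\pm\|\lesssim\varepsilon.\tag{7.2}$$
This gives the upper bound in (d).

For the lower bound, we recall the linear estimate of [K]. Linearize at the steady state and use the coordinates $(x-ty,y)$. On a mode $k\ne0$, let $p_1$ and $p_2$ be the Fourier transforms of vorticity and current, divided by $|K|$. With $b=k(\eta-kt)/|K|^2$,
$$\dot p_1=bp_1+i\alpha kp_2,\qquad\dot p_2=-bp_2+i\alpha kp_1.$$
For $p_3=p_1-bp_2/(i\alpha k)$, this becomes
$$\dot p_2=i\alpha kp_3,\qquad\dot p_3=i\alpha kp_2+\frac{b^2-\dot b}{i\alpha k}p_2.$$
Since $\int_{\mathbb R}|b^2-\dot b|\,dt\le C$, the linear propagator is uniformly bounded on $L^2$, forward and backward in time.

The nonlinear terms have $L^2$ norm $\lesssim\varepsilon^2(1+t)$. For $t\le\varepsilon^{-4/9}$, Duhamel's formula therefore gives
$$\|(Z^+,Z^-)_{\ne}(t)\|\ge c\varepsilon_{\ne}-C\varepsilon^{10/9}.$$
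After time $\varepsilon^{-4/9}$, conclusion 1 shows that $\|h^\pm_{\ne}\|$ changes by at most $C\varepsilon^{1+2\theta/9}$. Using (b), we obtain throughout the stated time range
$$\|(h^+,h^-)_{\ne}(t)\|\ge c\varepsilon_{\ne}-C\varepsilon^{1+2\theta/9}-C\varepsilon(1+t)^{-1}.$$
Since $\|\partial_zh^\pm\|\ge\|h^\pm_{\ne}\|$, (7.2) gives the lower bound in (d). ∎
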